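\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{question}[thm]{Question}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\db}{\bar\partial}

\title{Complete cyclic minimal surfaces are embedded}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A holomorphic $n$-differential on the disk, or a nonzero one on the plane, determines a complete minimal immersion into $SL(n,\R)/SO(n)$ through the Toda equations. For every $n\geq 3$, we prove that this immersion is a bi-Lipschitz embedding with a constant depending only on $n$. In particular, the minimal surface of a cyclic Higgs bundle in the Hitchin component is embedded in every rank. We also extend to all ranks the theorem that a complete hyperbolic affine sphere in $\R^3$ is properly embedded.
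\end{abstract}
\maketitle

\section{Introduction}
Let $n\geq 3$, let $X$ be the unit disk $\D$ or the plane $\C$, and let $q$ be a holomorphic function on $X$, with $q\not\equiv 0$ if $X=\C$. The Toda equations for $q\,dz^n$ are
\begin{equation}\label{toda}
\partial\db\log h_j=g_{j-1}-g_j,\qquad 1\leq j\leq n.
\end{equation}
Here $\partial=\partial_z$, the unknowns $h_j$ are positive functions with $h_jh_{n+1-j}=1$, and
\[g_j=h_{j+1}/h_j\quad(1\leq j\leq n-1),\qquad g_0=g_n=|q|^2h_1/h_n.\]
These are Hitchin's equations for the cyclic Higgs bundles in the Hitchin section \cite{Hitchin,Baraglia}. They describe hyperbolic affine spheres when $n=3$, and maximal surfaces in $\mathbb{H}^{2,2}$ when $n=4$. A solution is \emph{complete} if the metrics $g_j|dz|^2$, $1\leq j\leq n-1$, are complete. Li and Mochizuki \cite{LM} proved that every $q$ has exactly one complete solution.

A solution defines a minimal surface as follows. Put $a_j=\frac12\partial\log h_j$, $b_j=\sqrt{g_j}$ for $1\leq j\leq n-1$, and $b_0=b_n=qh_1$. Equation (\ref{toda}) is the integrability condition for a frame $u_1,\dots,u_n:X\to\C^n$ satisfying
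\begin{equation}\label{frame}
\partial u_j=a_ju_j+b_ju_{j+1},\qquad \db u_j=-\bar a_ju_j+\bar b_{j-1}u_{j-1},\qquad \bar u_j=u_{n+1-j},
\end{equation}
with indices modulo $n$. Let $f(x)$ be the inner product on $\R^n$ for which the frame at $x$ is unitary. Since $u_1\wedge\dots\wedge u_n$ is constant, we obtain a map
\[f:X\longrightarrow N=SL(n,\R)/SO(n).\]
It is a conformal minimal immersion. We scale the metric of $N$ so that the induced metric is $\sigma=(g_1+\dots+g_n)|dz|^2$.

Our first main theorem is the following.
\begin{thm}\label{main}
For each $n\geq3$ there is a constant $c_n>0$ such that, for every $q$, the minimal immersion of the complete solution satisfies
\[c_n\,d_\sigma(x,y)\leq d_N(f(x),f(y))\leq d_\sigma(x,y)\qquad\text{for all }x,y\in X.\]
\end{thm}
No growth or invariance condition is imposed on $q$. The theorem answers the next question affirmatively.
\begin{question}\label{Q}
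Is the minimal immersion of a complete solution always a proper embedding?
\end{question}

In low rank one can use an auxiliary geometry. For $n=3$, complete hyperbolic affine spheres are properly embedded, by the solution of Calabi's conjecture \cite{ChengYau,AMLi}. Benoist and Hulin \cite{BH} showed that their metrics are uniformly comparable to Hilbert metrics. For $n=4$, complete maximal surfaces are entire spacelike graphs \cite{CTT,LTW}.

For general $n$, Sanders \cite{Sanders} studied the immersion property for Hitchin representations, Dai and Li \cite{DL1,DL2} proved curvature estimates, and Labourie \cite{LabCyclic} proved infinitesimal rigidity; see also \cite{Nie,RT}. The closest result to ours is due to Bronstein, Davalo and Li \cite{BDL}. Using nested cones, they prove embeddedness and a uniform quasi-isometry estimate for a different family of cyclic Higgs bundles, attached to the minimal rather than the principal $\mathfrak{sl}_2$-triple. They also treat maximal surfaces in $\mathbb{H}^{2,p}$. To our knowledge, Question \ref{Q} was open for every $n\geq5$, even for differentials lifted from closed surfaces.

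The proof of injectivity uses a sharp inequality between the frames at two points, which is our second main theorem. Let $u_1^*,\dots,u_n^*$ be the dual frame and $m=\lfloor\frac{n-1}{2}\rfloor$. For $0\leq k\leq m$, define the real-valued function
\[D_k(x,y)=\det\big(\langle u_i^*(x),u_j(y)\rangle\big)_{k<i,j\leq n-k}.\]
It equals $1$ when $x=y$.
\begin{thm}\label{twopoint}
For every complete solution, $D_k\geq1$ on $X\times X$ for $1\leq k\leq m$.
\end{thm}

We first prove both theorems for closed surfaces, with constants independent of the surface, and then pass to a limit. Theorem \ref{twopoint} comes from a maximum principle on $X\times X$, applied to all the $D_k$ at once. Two-point maximum principles for a single inner product were used for maximal surfaces in \cite{BS,CTT,LTW}. For the distance estimate, we attach to each point of the limit curve a function on $X$ whose gradient is bounded away from zero, and we follow its gradient lines.

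\begin{rem}
Completeness is necessary. For $q=e^{nz}$ on $\C$, the functions $h_j=|e^z|^{2j-n-1}$ solve (\ref{toda}), and the corresponding $f$ factors through $z\mapsto e^z$. Theorem \ref{main} also fails for $n=2$, where the image for $q=1$ is a geodesic. Our constant $c_n$ is not explicit, and we make no claim about non-cyclic Higgs bundles.
\end{rem}

\subsection{Geometric applications}
\subsubsection{Hitchin representations}
A holomorphic $n$-differential on a closed hyperbolic Riemann surface $\Sigma=\Gamma\backslash\D$ defines a Hitchin representation $\rho:\Gamma\to SL(n,\R)$, for which $f$ is equivariant. Let $\ell_\rho(\gamma)$ and $\ell_\sigma(\gamma)$ be the translation lengths of $\gamma$ on $N$ and on $(\D,\sigma)$. Let $\delta_\rho$ and $\delta_\sigma$ be the exponential growth rates of the orbits.
\begin{thm}\label{closed}
The minimal surface $\Sigma\to\rho(\Gamma)\backslash N$ is embedded. Moreover,
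\[c_n\ell_\sigma\leq\ell_\rho\leq\ell_\sigma,\qquad \delta_\sigma\leq\delta_\rho\leq c_n^{-1}\delta_\sigma.\]
\end{thm}
The constant is independent of the genus, the complex structure and the differential.

\subsubsection{Affine spheres in higher rank}
Put $r=n-2m\in\{1,2\}$. Define $F:X\to\Lambda^r\R^n$ by $F=u_{m+1}$ for odd $n$, and by $F=i\,u_{m+1}\wedge u_{m+2}$ for even $n$. Up to an affine change of coordinates, $F$ is the affine sphere when $n=3$, and the maximal surface in $\mathbb{H}^{2,2}$ when $n=4$.
\begin{thm}\label{affine}
For every $n\geq3$ and every complete solution, $F$ is a proper embedding.
\end{thm}

\section{Main tools}
This section states the known results that we use.

\subsection*{Estimates for complete solutions}(\cite[\S1.3, \S1.5]{LM}; \cite{DL1,DL2} for closed surfaces)
The complete solution exists and is unique. With $l=\lfloor n/2\rfloor$, it satisfies $g_0\leq g_1\leq\dots\leq g_l$, and $g_{j-1}/g_j\geq\frac{(j-1)(n-j+1)}{j(n-j)}$ for $2\leq j\leq l$. Since $g_j=g_{n-j}$, it follows that
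\begin{equation}\label{ratio}
g_0\leq g_1\leq g_j\leq g_l\leq ng_1,\qquad 1\leq j\leq n-1.
\end{equation}

\subsection*{The scalar vortex equation}(\cite[Theorem 3.1]{Li})
For every entire function $\phi\not\equiv0$, the equation $\triangle w=e^w-|\phi|^2e^{-(n-1)w}$ has a smooth solution on $\C$ with $e^w|dz|^2$ complete. Here $\triangle=4\partial\db$.

\subsection*{Frenet curves}(\cite{Hitchin,Baraglia,LabAnosov})
Call $q$ \emph{cocompact} if $X=\D$ and $q\,dz^n$ is invariant under a torsion-free cocompact Fuchsian group $\Gamma$. The complete solution is then the lift of the harmonic metric on $\Gamma\backslash\D$. There is a Hitchin representation $\rho$ such that $u_j(\gamma x)$ and $\rho(\gamma)u_j(x)$ differ by a complex factor of modulus one.

Labourie's theorem gives a continuous equivariant curve of full flags $\xi^1(\eta)\subset\dots\subset\xi^n(\eta)=\R^n$, $\eta\in S^1$, with the following properties. Let $\delta=\sum p_i\eta_i$ be an effective divisor on $S^1$ of degree $p\leq n$, with the $\eta_i$ distinct. Then the sum
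\[\xi(\delta)=\bigoplus\xi^{p_i}(\eta_i)\]
is direct, and $\xi(\delta)\to\xi^p(\eta)$ when all the $\eta_i$ tend to $\eta$. Consequently $\delta\mapsto\xi(\delta)$ is continuous on the compact space $\mathrm{Sym}^pS^1$ of such divisors.

We use the family $tq$, $0\leq t\leq1$, with a fixed frame at $0\in\D$. The solutions, the frames and the representations $\rho_t$ depend continuously on $t$. So do the curves $\xi_t$, by \cite[Theorem 5.13]{GW}.

\subsection*{The similarity principle}(\cite[Chapter III]{Vekua})
Suppose $\db\psi=A\psi+B\bar\psi$ on a connected domain, with $A,B$ smooth and $\psi\not\equiv0$. Then every zero of $\psi$ is isolated and has positive winding number.

\section{Local properties of the frame}
For $0\leq k\leq m$, let $V_k(x)\subset\R^n$ be the real subspace whose complexification is spanned by $u_{k+1}(x),\dots,u_{n-k}(x)$. Define $U_k(x)$ in the same way from the other $2k$ vectors. Put
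\[\omega_k=u_{k+1}\wedge\dots\wedge u_{n-k},\qquad\omega_k^*=u^*_{k+1}\wedge\dots\wedge u^*_{n-k},\]
so that $D_k(x,y)=\langle\omega_k^*(x),\omega_k(y)\rangle$. A holomorphic change of coordinate multiplies $u_j$ and $u_{n+1-j}$ by conjugate phases, and so preserves all these objects.

Two subspaces are called \emph{transverse} if they are complementary. We write $|\cdot|_x$ for the norms induced by $f(x)$. The letter $C$ denotes positive constants depending only on $n$. The goal of this section is to show that transversality at every point is automatically uniform.

\begin{prop}\label{uniform}
Consider a complete solution and $1\leq k\leq m$.\\
(1) Suppose that $W\subset\R^n$ is transverse to $V_k(x)$ for all $x\in X$. Then, for every $x$, $W$ is the graph of a linear map $U_k(x)\to V_k(x)$ whose norm with respect to $f(x)$ is at most $C$. The same holds with $U_k$ and $V_k$ exchanged.\\
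(2) The second fundamental form of $f$ has norm at most $C$.
\end{prop}

The dual frame satisfies
\begin{equation}\label{dual}
\partial u_j^*=-a_ju_j^*-b_{j-1}u_{j-1}^*,\qquad\db u_j^*=\bar a_ju_j^*-\bar b_ju_{j+1}^*.
\end{equation}
Hence $\hat u_j=i^{n+1}(-1)^ju^*_{n+1-j}$ solves (\ref{frame}) for the same $h_j$ and the function $(-1)^nq$. Its space $V_k$ is the annihilator of $U_k$. We refer to this as \emph{duality}.

\begin{lem}\label{tau}
Consider any solution on a connected domain. Let $1\leq k\leq m$ and $p=n-2k$, and let $\varphi_1,\dots,\varphi_p\in(\R^n)^*$ be independent. Put $\tau=\det(\varphi_i(u_{k+j}))_{1\leq i,j\leq p}$. Then $\tau$ does not vanish identically on any nonempty open set, and $\partial\db\log|\tau|\leq g_k$ wherever $\tau\neq0$.
\end{lem}
\begin{proof}
Conjugation reverses the order of the columns, so $\tau$ is real up to a constant factor.

Suppose $p\geq2$. Let $\omega^+$ be obtained from $\omega_k$ by replacing $u_{n-k}$ with $u_{n-k+1}$. Let $\omega^{+-}$ be obtained by also replacing $u_{k+1}$ with $u_k$. We have $a_{n+1-j}=-a_j$, $b_{n-k}=b_k$ and $\db\log b_k=\bar a_{k+1}-\bar a_k$. So (\ref{frame}) gives
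\begin{equation}\label{domega}
\partial\omega_k=b_k\omega^+,\qquad\db\partial\omega_k=g_k(\omega_k+\omega^{+-}).
\end{equation}
At a point where $\tau\neq0$, project $\C^n$ to $V_k\otimes\C$ along $\bigcap\ker\varphi_i$. Modulo $u_{k+2},\dots,u_{n-k-1}$, write the image of $u_{n-k+1}$ as $\alpha u_{n-k}+\beta u_{k+1}$. The image of $u_k$ is then $\bar\alpha u_{k+1}+\bar\beta u_{n-k}$. Hence $\partial\tau=b_k\alpha\tau$ and $\db\partial\tau=g_k(1+|\alpha|^2-|\beta|^2)\tau$, so that
\[\partial\db\log|\tau|=g_k(1-|\beta|^2)\leq g_k.\]
If $p=1$, the first formula in (\ref{domega}) still holds and $\db\partial\tau=g_k\tau$. This also gives the inequality.

Now suppose that $\tau\equiv0$ on an open set $O$. By (\ref{frame}), for $j\leq n-k-1$ the vectors $u_{k+1},\partial u_{k+1},\dots,\partial^ju_{k+1}$ span the same space as $u_{k+1},\dots,u_{k+1+j}$. So the Wronskian of the functions $\varphi_i(u_{k+1})$ with respect to $\partial$ vanishes on $O$. For $x\in O$, the formal power series
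\[\sum_{j\geq0}\varphi_i(\partial^ju_{k+1}(x))\,s^j/j!,\qquad 1\leq i\leq p,\]
therefore have zero Wronskian, and are linearly dependent over $\C$. Thus a nontrivial combination of the $\varphi_i$ kills $u_{k+1}(x),\dots,u_n(x)$.

In particular, $\det(\varphi_i(u_{n-p+j}))\equiv0$ on $O$. Up to a nonvanishing factor, this is the Wronskian of the $\varphi_i(u_n)$ with respect to $\db$. By the same argument, a nontrivial combination of the $\varphi_i$ kills every $\db^ju_n(x)$. These vectors span $\C^n$, which is a contradiction.
\end{proof}

We deduce an analogue of Hurwitz's theorem.
\begin{lem}\label{hurwitz}
Suppose that a sequence of solutions and frames converges in $C^\infty_{loc}$ on a connected domain, and that $W_i\to W$. If $W_i$ is everywhere transverse to the space $V_k$ of the $i$-th frame, then $W$ is everywhere transverse to the space $V_k$ of the limit frame. The same holds for $U_k$.
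\end{lem}
\begin{proof}
By duality it is enough to treat $V_k$. Apply Lemma \ref{tau} to convergent bases of the annihilators of the $W_i$. After multiplying by constants of modulus one, we get functions $\tau_i>0$ converging to $\tau$ in $C^\infty_{loc}$. We must show that $\tau(x)>0$ at every point $x$.

Solutions of (\ref{toda}) are real analytic by elliptic regularity, and hence so is $\tau$. If $\tau(x)=0$, Lemma \ref{tau} gives a linear real coordinate $s$ and an integer $p\geq1$ with $\partial_s^p\tau(x)\neq0$. On a small square around $x$, the functions $|\partial_s^p\tau_i|$ then have a common positive lower bound for large $i$. Apply the one-variable sublevel set estimate on each segment parallel to the $s$-axis. It shows that the part of the square where $\tau_i\leq\epsilon$ has area $O(\epsilon^{1/p})$, uniformly in $i$.

Hence the averages of $\log\tau_i$ over a fixed small disk centered at $x$ are bounded below. By Lemma \ref{tau}, there is a constant $A$ such that every $\log\tau_i-A|z-x|^2$ is superharmonic on this disk. So $\log\tau_i(x)$ is bounded below, contradicting $\tau(x)=0$.
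\end{proof}

\begin{proof}[Proof of Proposition \ref{uniform}]
The metric $\sigma'=g_l|dz|^2$ is complete. By (\ref{ratio}), its curvature $K=-2(2g_l-g_{l-1}-g_{l+1})/g_l$ lies in $[-4,0]$. On the unit ball about $x$, solve $\triangle_{\sigma'}\psi=K$ with zero boundary values. Since $\triangle_{\sigma'}d_{\sigma'}(x,\cdot)^2\geq4$, comparison gives $0\leq\psi\leq1$.

The metric $e^{2\psi}\sigma'$ is flat and dominates $\sigma'$. Its exponential map at $x$ is thus a holomorphic immersion $\D\to X$. The pulled-back solution satisfies $e^{-2}\leq g_l\leq1$. By (\ref{ratio}), it also satisfies $|\log h_j|\leq C$ and $|q|^2=g_0g_1\cdots g_{n-1}\leq1$. Normalize its frame at $0$ by an element of $GL(n,\R)$. Interior estimates for (\ref{toda}) show that all the solutions and frames obtained in this way, for all $q$ and $x$, form a precompact family in $C^\infty_{loc}(\D)$. This proves (2).

If (1) failed, a convergent sequence in this family would have subspaces $W_i$ that are everywhere transverse, with a limit that is not transverse at $0$. Lemma \ref{hurwitz} excludes this.
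\end{proof}

\section{Transversality on closed surfaces}
In Sections 4--6 we assume that $q$ is cocompact. Here we determine the position of the frame relative to the Frenet curve.

\begin{prop}\label{transverse}
Let $1\leq k\leq m$ and $x,y\in\D$.\\
(1) $U_k(x)$ is transverse to $\xi(\delta)$ for every $\delta$ of degree $n-2k$, and $V_k(x)$ is transverse to $\xi^{2k}(\eta)$ for every $\eta\in S^1$.\\
(2) As $y\to\eta\in S^1$, we have $U_k(y)\to\xi^{2k}(\eta)$ and $V_k(y)\to\xi^{n-2k}(\eta)$. Moreover, $|\omega_k(y)|_0\to\infty$ and $|\omega_k^*(y)|_0\to\infty$.\\
(3) $U_k(x)$ is transverse to $V_k(y)$.
\end{prop}

The proof deforms $q$ to $0$. It requires two lemmas on the family $\rho_t$.

\begin{lem}\label{joint}
For $p\leq n-1$, the map $(t,\delta)\mapsto\xi_t(\delta)$ is continuous on $[0,1]\times\mathrm{Sym}^pS^1$.
\end{lem}
\begin{proof}
We use induction on $p$, the case $p=0$ being trivial. Let $t_i\to t$ and $\delta_i\to\delta$, and write $\xi_i=\xi_{t_i}$. After passing to a subsequence, $\delta_i=\delta_i'+\eta_i$ with $\delta_i'\to\delta'$ and $\eta_i$ convergent, and $\xi_i(\delta_i)\to W$.

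Choose a set $E$ of $n-p$ points outside the support of $\delta$. Let $\epsilon$ be the sum of all but one of them. By induction, $P_i=\xi_i(\delta_i'+\epsilon)$ converges to $P=\xi_t(\delta'+\epsilon)$. These spaces have codimension two. Consider the map
\[\eta\longmapsto\xi_i(\delta_i'+\epsilon+\eta)\]
from $S^1$ to the circle of hyperplanes containing $P_i$. It is continuous, and the images of two distinct points span $\R^n$. So it is a homeomorphism.

For $\eta$ outside the support of $\delta'+\epsilon$, its value is $P_i\oplus\xi_i^1(\eta)$ for large $i$, which converges to $\xi_t(\delta'+\epsilon+\eta)$. By monotonicity, circle homeomorphisms that converge to a homeomorphism on a dense set converge uniformly. Evaluating at $\eta_i$, we obtain $W\subset\xi_t(\delta+\epsilon)$. The intersection of these hyperplanes over all choices of $\epsilon$ is $\xi_t(\delta)$. Hence $W=\xi_t(\delta)$.
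\end{proof}

The next lemma is the usual contraction property of Anosov representations, here with a varying representation.
\begin{lem}\label{dynamics}
Let $t_i\to t$, and let $\gamma_i\in\Gamma$ satisfy $\gamma_i(0)\to\eta\in S^1$ and $\gamma_i^{-1}(0)\to\eta'\in S^1$. Put $A_i=\Lambda^p\rho_{t_i}(\gamma_i)$, where $1\leq p\leq n-1$. Then $\|A_i\|\to\infty$. Every limit $T$ of a subsequence of $A_i/\|A_i\|$ has image $\Lambda^p\xi_t^p(\eta)$ and kernel $\{w:w\wedge\Lambda^{n-p}\xi_t^{n-p}(\eta')=0\}$.
\end{lem}
\begin{proof}
Let $\delta$ have degree $p$ and avoid $\eta'$. Then $\gamma_i\delta\to p\eta$, and Lemma \ref{joint} gives
\[\rho_{t_i}(\gamma_i)\xi_{t_i}(\delta)=\xi_{t_i}(\gamma_i\delta)\longrightarrow\xi_t^p(\eta).\]
The lines $\Lambda^p\xi_t(\delta)$ span $\Lambda^p\R^n$, so $T$ has the stated image. The adjoint of $A_i$ for the wedge pairing is $\Lambda^{n-p}\rho_{t_i}(\gamma_i^{-1})$. The same argument for the adjoint determines the kernel. Finally, $\det A_i=1$ and every $T$ has rank one, so $\|A_i\|\to\infty$.
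\end{proof}

\begin{proof}[Proof of Proposition \ref{transverse}]
We begin with (1) and (3) for $t=0$. Then $\R^n$ is the space of binary forms of degree $n-1$. The vector $u_j(x)$ is a multiple of $\zeta_x^{n-j}\bar\zeta_x^{j-1}$, where $\zeta_x$ is a complex linear form and $Q_x=|\zeta_x|^2$ is positive definite. So $V_k(x)$ consists of the forms divisible by $Q_x^k$. Similarly, $\xi^p(\eta)$ consists of the forms divisible by $\lambda_\eta^{n-p}$, where $\lambda_\eta$ is a real linear form.

No nonzero form of degree $n-1$ is divisible by both $Q_x^k$ and a product of $n-2k$ real linear forms. This proves the second half of (1). It also proves the first half, because the $SL(2,\R)$-invariant bilinear form satisfies $U_k(x)^\perp=V_k(x)$ and $\xi^p(\eta)^\perp=\xi^{n-p}(\eta)$.

For (3), restrict forms to the ellipse $\zeta_x=e^{i\theta}$. Elements of $U_k(x)$ only have frequencies of absolute value at least $n+1-2k$. They are therefore $L^2$-orthogonal to all forms $P$ of degree $n-1-2k$. If $Q_y^kP\in U_k(x)$, then $\int Q_y^kP^2d\theta=0$, and so $P=0$.

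Now consider the set of $t\in[0,1]$ for which (1) holds for all $x$, $\delta$ and $\eta$. It is open by Lemma \ref{joint}, since by equivariance we may restrict $x$ to a compact set. It is closed by Lemmas \ref{joint} and \ref{hurwitz}. Hence (1) holds for all $t$.

Next let $t_i\to t$ and $y_i\to\eta\in S^1$. Write $y_i=\gamma_ix_i$ with $x_i$ in a compact set. After passing to a subsequence, $x_i\to x$ and Lemma \ref{dynamics} applies. By (1), the limit $T$ is nonzero on $\Lambda^{n-2k}V_k(x)$ when $p=n-2k$, and on $\Lambda^{2k}U_k(x)$ when $p=2k$. Note that, up to a constant, $\omega_k^*$ is the wedge pairing with the product of the $2k$ frame vectors of $U_k$. This proves (2). It also shows that the extension of $V_k$ is jointly continuous on $[0,1]\times\overline\D$.

Finally, consider the set of $(t,x)\in[0,1]\times\D$ such that $U_k(x)$ is transverse to $V_k(y)$ for all $y\in\D$. By (1), transversality always holds for $y\in S^1$. So this set is open, by compactness of $\overline\D$. It is closed by Lemma \ref{hurwitz}, and it contains $\{0\}\times\D$. This proves (3).
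\end{proof}

\section{The two-point inequality}
\begin{prop}\label{twopointclosed}
Theorem \ref{twopoint} holds when $q$ is cocompact.
\end{prop}

We have $D_0=1$. By Proposition \ref{transverse}(3), each $D_k$ is nowhere zero, and hence positive. Put $D_{m+1}=1$ for even $n$, and $D_{m+1}=1/D_m$ for odd $n$.

\begin{lem}\label{minimum}
Let $1\leq k\leq m$. At a local minimum of $D_k$, we have $D_{k-1}D_{k+1}\leq D_k^2$.
\end{lem}
\begin{proof}
Let $M_{ij}=\langle u_i^*(x),u_j(y)\rangle$, so that $\overline{M_{ij}}=M_{n+1-i,n+1-j}$. For $1\leq k\leq m+1$, let $P_k$ be the principal minor of $M$ with indices $k,\dots,n-k$. An empty minor equals $1$. The principal minor with indices $k+1,\dots,n-k+1$ is $\bar P_k$.

Apply the Desnanot--Jacobi identity to the block with indices $k,\dots,n-k+1$, using its first and last rows and columns. The two non-principal minors that occur are conjugate; call them $R_k$ and $\bar R_k$. We get
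\begin{equation}\label{jacobi}
D_{k-1}D_k=|P_k|^2-|R_k|^2\leq|P_k|^2.
\end{equation}
For odd $n$ and $k=m+1$, the block has size one, and the inequality in (\ref{jacobi}) holds because both sides equal $1$.

By (\ref{domega}), $\partial_y$ acts on $D_k$ by replacing column $n-k$ with column $n-k+1$ and multiplying by $b_k(y)$. By (\ref{dual}), $\db_x$ does the same to the rows, with the factor $-b_k(x)$. Apply the Desnanot--Jacobi identity to the block with indices $k+1,\dots,n-k+1$, using its last two rows and columns. This gives
\[\db_x\partial_y\log D_k=-b_k(x)b_k(y)\frac{\bar P_kP_{k+1}}{D_k^2}.\]
By Lemma \ref{tau} and duality,
\[\partial_x\db_x\log D_k\leq g_k(x),\qquad\partial_y\db_y\log D_k\leq g_k(y).\]
At a local minimum, the complex Hessian of $\log D_k$ in $(x,y)$ is positive semidefinite. Hence $|P_kP_{k+1}|^2\leq D_k^4$. On the other hand, (\ref{jacobi}) gives $|P_kP_{k+1}|^2\geq D_{k-1}D_k^2D_{k+1}$.
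\end{proof}

\begin{proof}[Proof of Proposition \ref{twopointclosed}]
The function $D_k$ is invariant under the diagonal action of $\Gamma$. For $1\leq k\leq m$, Proposition \ref{transverse}(1),(2) shows that it tends to $+\infty$ as $y\to S^1$, uniformly for $x$ in a compact set. So $\log D_k$ attains its minimum $\mu_k$. We have $\mu_0=0$, and Lemma \ref{minimum} gives
\[\mu_{k-1}+\mu_{k+1}\leq2\mu_k\quad(1\leq k<m),\qquad\mu_{m-1}\leq\kappa\mu_m,\]
where $\kappa=2$ for even $n$ and $\kappa=3$ for odd $n$.

Suppose that $\min_j\mu_j<0$, and let $k$ be the largest index at which this minimum is attained. The first inequality rules out $k<m$. If $k=m$, the second gives $\mu_m\leq\kappa\mu_m$, which is impossible for $\mu_m<0$. Thus every $\mu_k$ is nonnegative.
\end{proof}

\section{The distance estimate}
This section proves the following estimate. Recall that $C$ depends only on $n$.
\begin{prop}\label{distance}
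If $q$ is cocompact, then for all $x,y$,
\begin{equation}\label{dist}
d_\sigma(x,y)\leq C\log\big(1+C\,|\omega_m^*(y)-\omega_m^*(x)|_x\big).
\end{equation}
\end{prop}

The space $V_m$ has dimension $r\in\{1,2\}$. For $\eta\in S^1$, choose $w_\eta\in\Lambda^r\xi^r(\eta)$ with $|w_\eta|_0=1$, and put
\[\tau_\eta(x)=|\langle\omega_m^*(x),w_\eta\rangle|.\]
By Propositions \ref{transverse}(1) and \ref{uniform}(1),
\begin{equation}\label{compare}
0<|w_\eta|_x\leq C\tau_\eta(x).
\end{equation}
To bound the gradient of $\log\tau_\eta$ from below, we need one more transversality statement.

\begin{lem}\label{threepoint}
For all $x,y\in\D$ and $\eta\in S^1$, the space $W=U_{m-1}(x)+\xi^2(\eta)$ is transverse to $V_m(y)$.
\end{lem}
\begin{proof}
The space $U_{m-1}(x)$ is transverse to $\xi(\delta)$ for every $\delta$ of degree $r+2$. This is Proposition \ref{transverse}(1) if $m\geq2$, and the Frenet property if $m=1$. In particular, $\dim W=2m$. Let $\varphi\neq0$ be a real linear form that kills $W$. Then
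\begin{equation}\label{zeros}
\varphi\text{ kills no }\xi(\delta)\text{ with }\deg\delta=r+2.
\end{equation}
We must show that $\varphi$ does not kill $V_m(y)$.

We first find a form $\varphi_0$ that kills $U_m(x)$ and such that $\varphi_s=(1-s)\varphi_0+s\varphi$ satisfies
\begin{equation}\label{path}
\varphi_s|_{\xi^r(\eta')}\neq0\qquad\text{for all }\eta'\in S^1\text{ and }0\leq s<1.
\end{equation}

Suppose $r=1$. Take $\varphi_0$ with kernel $U_m(x)$. It kills no $\xi^1(\eta')$. Let $G(\eta')$ be the ratio $\varphi/\varphi_0$ on $\xi^1(\eta')$. The function $G$ is continuous, and by (\ref{zeros}) it has no zero on the connected set $S^1\setminus\{\eta\}$. Choose the sign of $\varphi_0$ so that $G\geq0$. Then (\ref{path}) holds.

Suppose $r=2$. If $\varphi$ kills $\xi^1$ at a point other than $\eta$, call this point $\eta_1$. Otherwise put $\eta_1=\eta$. Take $\varphi_0$ with kernel $U_m(x)+\xi^1(\eta_1)$. By Proposition \ref{transverse}(1), it kills no $\xi(\eta_1+\eta')$. Let $G(\eta')$ be the ratio $\varphi/\varphi_0$ on the line $\xi(\eta_1+\eta')/\xi^1(\eta_1)$. Again $G$ is continuous and has no zero on $S^1\setminus\{\eta\}$. This follows from (\ref{zeros}) if $\eta_1\neq\eta$, and from the choice of $\eta_1$ otherwise. Choose the sign of $\varphi_0$ so that $G\geq0$. For $s<1$, the form $\varphi_s$ then kills $\xi^1(\eta_1)$ but no $\xi(\eta_1+\eta')$. So it is nonzero on $\xi^2(\eta_1)$, and on $\xi^1(\eta')$ for every $\eta'\neq\eta_1$. This proves (\ref{path}).

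Let $S$ be the set of $s\in[0,1]$ such that $\varphi_s|_{V_m(y)}\neq0$ for all $y\in\D$. Proposition \ref{transverse}(3) gives $0\in S$. By (\ref{path}) and Proposition \ref{transverse}(2), the set $S\cap[0,1)$ is open in $[0,1)$.

We claim that $S$ is closed. For $r=1$, this is Lemma \ref{hurwitz}. For $r=2$, the function $\psi_s=\varphi_s(u_{m+2})$ vanishes exactly where $\varphi_s$ kills $V_m$, and it solves
\[\db\psi_s=-\bar a_{m+2}\psi_s+b_{m+1}\bar\psi_s.\]
If $\psi_s\equiv0$, then (\ref{frame}) would force $\varphi_s$ to kill the whole frame. So the similarity principle applies. Any zero of $\psi_s$ has positive winding number, and therefore persists for nearby $s$. This proves the claim, and hence $1\in S$.
\end{proof}

\begin{lem}\label{gradient}
For every $\eta\in S^1$, we have $|\nabla\log\tau_\eta|_\sigma\geq1/C$ on $\D$.
\end{lem}
\begin{proof}
Fix $x$. By Lemma \ref{threepoint} and Proposition \ref{uniform}(1), the space $U_{m-1}(x)+\xi^2(\eta)$ is the graph of a map $U_m(x)\to V_m(x)$ of norm at most $C$. This map vanishes on $U_{m-1}(x)$. Therefore, at $x$,
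\begin{equation}\label{components}
|u_{m+1}^*(v)|\leq C|u_m^*(v)|\qquad\text{for all }v\in\xi^2(\eta).
\end{equation}
By (\ref{ratio}), it is enough to prove that $|\partial\log\tau_\eta|\geq b_m/C$. If $r=1$, then $\partial u_{m+1}^*=-b_mu_m^*$, and this follows from (\ref{components}).

Suppose $r=2$. Then $u_{m+1}^*:\xi^2(\eta)\to\C$ is a real linear isomorphism, with conjugate $u^*_{m+2}$. So on $\xi^2(\eta)$ we can write
\[u_m^*=\alpha u_{m+1}^*+\beta u_{m+2}^*,\]
and (\ref{components}) says that $\big||\alpha|-|\beta|\big|\geq1/C$. The same holds for every $tq$, so the sign of $|\alpha|-|\beta|$ may be computed at $t=0$.

In that case $\xi^2(\eta)$ has a basis $v(\theta),v'(\theta)$, where $v(\theta)=(e^{-i\theta}\zeta_x+e^{i\theta}\bar\zeta_x)^{n-1}$. The coordinates $u_{m+1}^*(v(\theta))$ and $u_m^*(v(\theta))$ are nonzero constant multiples of $e^{-i\theta}$ and $e^{-3i\theta}$. Hence $u_{m+1}^*$ and $u_m^*$ induce the same orientation on $\xi^2(\eta)$, which means $|\alpha|>|\beta|$.

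It follows that $|\alpha|\geq1/C$ for all $t$. By (\ref{dual}), $\partial\omega_m^*=-b_mu_m^*\wedge u_{m+2}^*$. Thus $|\partial\log\tau_\eta|=b_m|\alpha|\geq b_m/C$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{distance}]
Fix $y$. Let $s\mapsto\Phi(s,\eta)$ be the trajectory of $-\nabla\log\tau_\eta$ starting at $y$, parametrized by $\sigma$-arclength. By Lemma \ref{gradient} and completeness, it exists for all $s\geq0$ and is continuous in $(s,\eta)$. Moreover,
\begin{equation}\label{decay}
\tau_\eta(\Phi(s,\eta))\leq e^{-s/C}\tau_\eta(y).
\end{equation}

We claim that $\Phi(s,\eta)\to\eta$ in $\overline\D$ as $s\to\infty$, uniformly in $\eta$. Suppose that $s_i\to\infty$, $\eta_i\to\eta$ and $x_i=\Phi(s_i,\eta_i)\to x_\infty\in\overline\D$. By (\ref{decay}), $\tau_{\eta_i}(x_i)\to0$, so $x_\infty\notin\D$. If $x_\infty\in S^1\setminus\{\eta\}$, then $U_m(x_i)$ converges to $\xi^{2m}(x_\infty)$, which is transverse to $\xi^r(\eta)$. Since $|\omega_m^*(x_i)|_0\to\infty$, this would give $\tau_{\eta_i}(x_i)\to\infty$. Hence $x_\infty=\eta$, as claimed.

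Now fix $x\in\D$. The loop $\Phi(s,\cdot)$ is constant for $s=0$, and winds once around $x$ for large $s$. Therefore $x=\Phi(s,\eta)$ for some $s$ and $\eta$. By (\ref{decay}),
\[d_\sigma(x,y)\leq s\leq C\log\frac{\tau_\eta(y)}{\tau_\eta(x)}.\]
Finally, $\tau_\eta(y)\leq\tau_\eta(x)+|\omega_m^*(y)-\omega_m^*(x)|_x\,|w_\eta|_x$. Together with (\ref{compare}), this gives (\ref{dist}).
\end{proof}

\section{Complete solutions}
We now remove the group $\Gamma$ and prove the main theorems.

\begin{prop}\label{general}
Every complete solution satisfies (\ref{dist}) and $D_k\geq1$ for $1\leq k\leq m$.
\end{prop}
\begin{proof}
For a complete solution, put $a=8/(n-1)$ and define $w$ by
\[e^w=a\,(g_1\cdots g_{n-1})^{1/(n-1)}.\]
Equation (\ref{toda}) gives $\triangle w=a(g_1-g_0)$. Writing $\phi=a^{n/2}q$ and using (\ref{ratio}), we obtain
\begin{equation}\label{scalar}
\tfrac1ne^w-|\phi|^2e^{-(n-1)w}\leq\triangle w\leq e^w-|\phi|^2e^{-(n-1)w}.
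\end{equation}
For a disk $B$ with center $z_0$ and radius $R$, let $w_B=\log\frac{8R^2}{(R^2-|z-z_0|^2)^2}$, so that $\triangle w_B=e^{w_B}$.

\emph{Step 1: a convergence criterion.} Let $X_i$ be disks that increase to $X$, where we allow $X_i=X=\D$. Consider the complete solutions on $X_i$ for functions $q_i$ that converge to $q$ locally uniformly. Assume that they satisfy the proposition. Assume also that $w_i\geq w_-$, where $e^{w_-}|dz|^2$ is a fixed complete metric on $X$. We claim that the proposition then holds for $q$.

Let $B$ be a disk with closure in $X$. At a maximum point of $w_i-w_B$ in $B$, the first inequality in (\ref{scalar}) gives
\[\tfrac1ne^{w_i}-|\phi_i|^2e^{-(n-1)w_i}\leq e^{w_B}.\]
The $\phi_i$ are uniformly bounded on $B$, and $w_B$ is bounded below. So $w_i-w_B$ has an upper bound independent of $i$. Hence the $w_i$ are locally uniformly bounded. By (\ref{ratio}), so are the corresponding functions $\log h_j$.

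A subsequence of the solutions and normalized frames therefore converges in $C^\infty_{loc}$. The limit is complete, by (\ref{ratio}) and the bound $w_i\geq w_-$. By uniqueness, it is the complete solution for $q$. Since $\sigma$ is complete and $\sigma_i\to\sigma$ locally uniformly, we have $d_{\sigma_i}(x,y)\to d_\sigma(x,y)$. Both inequalities thus pass to the limit.

\emph{Step 2: the disk.} Choose nested finite-index subgroups $\Gamma_i$ of a closed surface Fuchsian group, with trivial intersection. For a polynomial $P$, the Poincar\'e series $\sum_{\gamma\in\Gamma_i}P(\gamma z)\gamma'(z)^n$ converge to $P$ locally uniformly. Indeed, the differences are tails of one series that converges absolutely and locally uniformly. So every holomorphic $q$ on $\D$ is a locally uniform limit of cocompact functions $q_i$.

Propositions \ref{twopointclosed} and \ref{distance} apply to the $q_i$. The function $w_i-w_\D$ descends to a closed surface. At its minimum, (\ref{scalar}) gives $0\leq e^{w_i}-e^{w_\D}$, so $w_i\geq w_\D$ everywhere. Step 1 now proves the proposition for $q$, and also gives $w\geq w_\D$. By scaling, the same conclusions hold on every disk.

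\emph{Step 3: the plane.} Let $q\not\equiv0$ be entire. Consider the complete solutions for the restrictions of $q$ to $X_i=\{|z|<i\}$. Let $w_-$ be the complete solution of the scalar vortex equation for $\phi$, given by \cite{Li}. By Step 2, $w_i-w_-\to+\infty$ at $\partial X_i$, so this function has an interior minimum. The right side of (\ref{scalar}) is strictly increasing in $w$, so the minimum cannot be negative. Hence $w_i\geq w_-$, and Step 1 applies.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{twopoint}]
Theorem \ref{twopoint} is contained in Proposition \ref{general}. The upper bound in Theorem \ref{main} holds because $f$ is an isometric immersion.

Put $d=d_N(f(x),f(y))$. Since $|\omega_m^*(y)|_y=1$, we have $|\omega_m^*(y)|_x^2\leq e^{Cd}$. Theorem \ref{twopoint} then gives
\[|\omega_m^*(y)-\omega_m^*(x)|_x^2=|\omega_m^*(y)|_x^2-2D_m(y,x)+1\leq e^{Cd}-1.\]
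Substituting into (\ref{dist}), we obtain
\begin{equation}\label{holder}
d_\sigma(x,y)\leq C(d+\sqrt d).
\end{equation}

By Proposition \ref{uniform}(2), the images of $\sigma$-geodesics have geodesic curvature at most $C$ in $N$. So there is $\epsilon_n>0$ such that $d\geq\frac12d_\sigma(x,y)$ whenever $d_\sigma(x,y)\leq\epsilon_n$. If $d_\sigma(x,y)\geq\epsilon_n$, then (\ref{holder}) gives a positive lower bound for $d$ that depends only on $n$. In that case $\sqrt d\leq Cd$, and (\ref{holder}) yields $d_\sigma(x,y)\leq Cd$.
\end{proof}

\section{Hitchin representations and affine spheres}
It remains to deduce the two applications.

\begin{proof}[Proof of Theorem \ref{closed}]
The representation $\rho$ is discrete and faithful \cite{LabAnosov}, so $\rho(\Gamma)\backslash N$ is a manifold. If $f(x)=\rho(\gamma)f(y)=f(\gamma y)$, then $x=\gamma y$ by Theorem \ref{main}. So $\Sigma\to\rho(\Gamma)\backslash N$ is an injective immersion of a compact surface, and hence an embedding.

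Both $N$ and $(\D,\sigma)$ are simply connected and nonpositively curved. Therefore
\[\ell_\rho(\gamma)=\lim_{p\to\infty}\tfrac1p\,d_N(f(x),f(\gamma^px)),\qquad\ell_\sigma(\gamma)=\lim_{p\to\infty}\tfrac1p\,d_\sigma(x,\gamma^px),\]
and Theorem \ref{main} gives the comparison of lengths. It also shows that the set of $\gamma$ with $d_N(f(x),f(\gamma x))\leq R$ contains $\{\gamma:d_\sigma(x,\gamma x)\leq R\}$ and is contained in $\{\gamma:d_\sigma(x,\gamma x)\leq R/c_n\}$. This gives the comparison of growth rates.
\end{proof}

\begin{proof}[Proof of Theorem \ref{affine}]
The map $F$ is a constant multiple of $\omega_m$. By (\ref{frame}), $\partial F$ and $\db F$ are linearly independent, so $F$ is an immersion. Applying Proposition \ref{general} to the dual frame, we get
\[d_\sigma(x,y)\leq C\log\big(1+C|F(y)-F(x)|_x\big).\]
Hence $F$ is injective. For fixed $x$, the inequality shows that preimages of bounded sets are $\sigma$-bounded. Since $\sigma$ is complete, $F$ is proper.
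\end{proof}

\begin{thebibliography}{LTW24}
\bibitem[Bar15]{Baraglia} D. Baraglia, \emph{Cyclic Higgs bundles and the affine Toda equations}, Geom. Dedicata 174 (2015).
\bibitem[BH13]{BH} Y. Benoist and D. Hulin, \emph{Cubic differentials and finite volume convex projective surfaces}, Geom. Topol. 17 (2013).
\bibitem[BS10]{BS} F. Bonsante and J.-M. Schlenker, \emph{Maximal surfaces and the universal Teichm\"uller space}, Invent. Math. 182 (2010).
\bibitem[BDL26]{BDL} S. Bronstein, C. Davalo and Q. Li, \emph{Anosov representations from cyclic Higgs bundles}, arXiv:2611.14302.
\bibitem[CY86]{ChengYau} S.-Y. Cheng and S.-T. Yau, \emph{Complete affine hypersurfaces. Part I. The completeness of affine metrics}, Comm. Pure Appl. Math. 39 (1986).
\bibitem[CTT19]{CTT} B. Collier, N. Tholozan and J. Toulisse, \emph{The geometry of maximal representations of surface groups into $SO_0(2,n)$}, Duke Math. J. 168 (2019).
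\bibitem[DL19]{DL1} S. Dai and Q. Li, \emph{Minimal surfaces for Hitchin representations}, J. Differential Geom. 112 (2019).
\bibitem[DL20]{DL2} S. Dai and Q. Li, \emph{On cyclic Higgs bundles}, Math. Ann. 376 (2020).
\bibitem[GW12]{GW} O. Guichard and A. Wienhard, \emph{Anosov representations: domains of discontinuity and applications}, Invent. Math. 190 (2012).
\bibitem[Hit92]{Hitchin} N. Hitchin, \emph{Lie groups and Teichm\"uller space}, Topology 31 (1992).
\bibitem[Lab06]{LabAnosov} F. Labourie, \emph{Anosov flows, surface groups and curves in projective space}, Invent. Math. 165 (2006).
\bibitem[Lab17]{LabCyclic} F. Labourie, \emph{Cyclic surfaces and Hitchin components in rank 2}, Ann. of Math. 185 (2017).
\bibitem[LTW24]{LTW} F. Labourie, J. Toulisse and M. Wolf, \emph{Plateau problems for maximal surfaces in pseudo-hyperbolic spaces}, Ann. Sci. \'Ec. Norm. Sup\'er. 57 (2024).
\bibitem[Li92]{AMLi} A.-M. Li, \emph{Calabi conjecture on hyperbolic affine hyperspheres (2)}, Math. Ann. 293 (1992).
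\bibitem[Li19]{Li} Q. Li, \emph{On the uniqueness of vortex equations and its geometric applications}, J. Geom. Anal. 29 (2019).
\bibitem[LM20]{LM} Q. Li and T. Mochizuki, \emph{Complete solutions of Toda equations and cyclic Higgs bundles over non-compact surfaces}, arXiv:2010.05401.
\bibitem[Nie22]{Nie} X. Nie, \emph{Cyclic Higgs bundles and minimal surfaces in pseudo-hyperbolic spaces}, arXiv:2206.13357.
\bibitem[RT25]{RT} N. Rungi and A. Tamburelli, \emph{Para-complex geometry and cyclic Higgs bundles}, arXiv:2503.01615.
\bibitem[San14]{Sanders} A. Sanders, \emph{Hitchin harmonic maps are immersions}, arXiv:1407.4513.
\bibitem[Vek62]{Vekua} I. N. Vekua, \emph{Generalized analytic functions}, Pergamon Press, 1962.
\end{thebibliography}
\end{document}
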